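\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thmgl}{Theorem}
\newtheorem{lemgl}{Lemma}
\newtheorem*{cornn}{Corollary}
\theoremstyle{definition}
\newtheorem*{remsnn}{Remarks}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\g}{\mf g}
\newcommand{\h}{\mf h}
\newcommand{\m}{\mf m}
\newcommand{\q}{\mf q}
\newcommand{\s}{\mf s}
\newcommand{\z}{\mf z}
\newcommand{\fa}{\mf a}
\newcommand{\fk}{\mf k}
\newcommand{\fl}{\mf l}
\newcommand{\fu}{\mf u}
\newcommand{\gl}{\mf{gl}}
\newcommand{\spl}{\mf{sl}}
\newcommand{\so}{\mf{so}}
\newcommand{\syp}{\mf{sp}}
\newcommand{\Hr}{H^1_{\rm res}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
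\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The first Kac--Weisfeiler conjecture for algebraic groups]{On the first Kac--Weisfeiler conjecture for the Lie algebra of a linear algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $\g$ be a restricted Lie algebra over $k$.
The first Kac--Weisfeiler conjecture asserts that the largest dimension of a simple $\g$-module is $p^{(\dim\g-\ind\g)/2}$.
We prove it for the Lie algebra of every linear algebraic group when $p\ge31$.
The earlier results for arbitrary groups required $p$ to exceed a bound depending on the group.
The proof expresses the conjecture as the absence of torsion in a first restricted cohomology group.
\end{abstract}

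\maketitle

\section*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $\g$ be a finite-dimensional restricted Lie algebra over $k$.
The simple $\g$-modules have bounded dimension, and we write $M(\g)$ for the maximum.
For $\chi\in\g^*$ let $\g_\chi$ be the radical of the form $B_\chi(x,y)=\chi([x,y])$.
The {\it index} $\ind\g$ is the least value of $\dim\g_\chi$, and $r(\g)=\dim\g-\ind\g$ is the largest rank of $B_\chi$.
In 1971 Kac and Weisfeiler \cite{WK} conjectured that
\begin{equation}\label{eq.KW}
M(\g)=p^{r(\g)/2}.
\end{equation}
We prove \eqref{eq.KW} for $\g=\Lie(G)$, where $G$ is any linear algebraic group and $p\ge31$.
There is no condition on the dimension of $G$, on its rank or on its unipotent radical.
For $p\le29$, and for arbitrary restricted Lie algebras, we do not settle the conjecture.

Section~\ref{s.prelim} collects the results that we quote and introduces a class of restricted Lie algebras, called admissible, which contains every $\Lie(G)$.
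In Section~\ref{s.torsion} we prove Theorem~\ref{thm.criterion}, a criterion for \eqref{eq.KW} in terms of the nilpotent elements of $\g_\chi$.
In Section~\ref{s.stabilisers} we prove Theorem~\ref{thm.stabilisers}, which says that admissibility passes to generic stabilisers in irreducible modules.
In Section~\ref{s.main} these are combined to give the main result, Theorem~\ref{thm.main}.

We recall what was known. The conjecture holds for completely solvable and for classical Lie algebras \cite{WK}.
Premet and Skryabin \cite{PS} proved that $M(\g)\ge p^{r(\g)/2}$ always, with equality when some $\g_\chi$ is a torus.
Martin, Stewart and Topley \cite{MST} proved \eqref{eq.KW} for restricted subalgebras of $\gl_d$ when $p>p_0(d)$,
and Tikaradze \cite{Ti} gave another proof for the reductions modulo large primes of a fixed algebraic Lie algebra.
Both proofs come from characteristic $0$, so neither gives a prime that works for all groups.
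Ma \cite{Ma} recently treated the restricted Melikian algebra, and Ma and Premet \cite{MP} record the general conjecture as open.
The formula can fail if $\g$ is not restricted \cite{To}.
The case of algebraic groups is also the subject of the thesis \cite{Sc}, which was not available to us.

Our starting point is Tange's proof \cite{Ta} that $H^1(G_1,k[\g])=0$ for reductive $G$, under mild hypotheses.
He views this group as a module over a ring of invariants.
It vanishes at the generic point, because the stabiliser there is a torus.
It is torsion-free, by a Nakayama argument, because the invariants of the special fibre lift.
We apply this to the family which deforms the field $k(\g^*)$ into the enveloping algebra, and we use the second step in the opposite direction.
The conjecture says exactly that the invariants of the special fibre lift, so it is equivalent to the torsion-freeness of a first restricted cohomology group.
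We then test torsion classes at a generic $\chi$, where only the stabiliser $\g_\chi$ matters.
This succeeds if its nilpotent elements satisfy $(\ad x)^p=0$.

To reach that situation we use the classical induction over abelian and Heisenberg ideals, as in \cite{WK} and \cite[Ch.~10]{Dix}.
Its difficulty in characteristic $p$ is that stabilisers need not be smooth, so one leaves the class of algebraic Lie algebras.
Because of Theorem~\ref{thm.criterion} we need no information about the stabilisers inside simple factors of small rank, and the classical factors of large rank can be treated uniformly.
For them we follow the pattern of Elashvili's classification in characteristic $0$ \cite{El}, using castling \cite{SK} and dimension counts in the style of \cite{GG}.

\section{Preliminaries}\label{s.prelim}
Lie algebras are finite-dimensional over $k$.
A property holds for a {\it generic} point of an irreducible variety if it holds on a non-empty open subset.
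An element $x$ of a restricted Lie algebra is {\it nilpotent} if $x^{[p]^j}=0$ for some $j$.
A restricted Lie algebra is {\it unipotent} if all its elements are nilpotent.

\subsection{The centre of the enveloping algebra}\label{ss.centre}
Let $U=\bigcup_iU_i$ be the enveloping algebra of $\g$ with its usual filtration, let $S=\gr U=k[\g^*]$ and let $K$ be the field of fractions of $S$.
Let $Z$ be the centre of $U$ and $Z_p$ the subalgebra generated by the central elements $x^p-x^{[p]}$, $x\in\g$.
Then $U$ is free of rank $p^{\dim\g}$ over $Z_p$, and $\gr Z_p=S^p$.
A module has {\it $p$-character} $\chi\in\g^*$ if each $x^p-x^{[p]}$ acts on it as $\chi(x)^p$. We use two known facts.
\begin{enumerate}[(Z1)]
\item The rank of $U$ over $Z$ is $M(\g)^2$. For generic $\chi$, every simple module with $p$-character $\chi$ has dimension $M(\g)$. See \cite{Zas} and \cite[\S4]{PS}.
\item $[K:K^\g]=p^{r(\g)}$. See \cite[Thm.~5.2]{Skr}.
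\end{enumerate}

\subsection{Restricted derivations}
Let $E$ be a restricted $\g$-module. A {\it restricted derivation} is a linear map $c:\g\to E$ with
$c([x,y])=xc(y)-yc(x)$ and $c(x^{[p]})=x^{p-1}c(x)$. It is {\it inner} if $c(x)=xw$ for some $w\in E$.
The first restricted cohomology group $\Hr(\g,E)$ is the space of restricted derivations modulo the inner ones \cite[I.9.19]{Jan}.

\begin{lemgl}\label{lem.generic}
Let $c:\g\to S$ be a restricted derivation. Suppose that, for generic $\chi$, the function $c(a)$ vanishes at $\chi$ for all $a\in\g_\chi$.
Then $c$ is inner as a derivation into $K$.
\end{lemgl}
\begin{proof}
The action of $\g$ gives a $K$-linear map $\alpha:K\ot\g\to\Der_k(K)$ of rank $r=r(\g)$.
If $\sum f_i\ot x_i\in\Ker\alpha$ with $f_i\in S$, then $\sum f_i(\chi)x_i\in\g_\chi$ for all $\chi$. Hence $\sum f_ic(x_i)=0$.

Make $E=K\oplus K\epsilon$ into a restricted $\g$-module by $x(f+g\epsilon)=x(f)+gc(x)+x(g)\epsilon$. We have just seen that $\Ker\alpha$ acts as zero on $E$.
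Choose $x_1,\dots,x_r\in\g$ whose images span the image of $\alpha$.
Then the ring $\mc D$ of operators on $E$ generated by $K$ and $\g$ is spanned over $K$ by the $p^r$ monomials $x_1^{j_1}\cdots x_r^{j_r}$ with $0\le j_i<p$.
The submodule $K$ is simple with endomorphism ring $K^\g$, so $\mc D$ maps onto $\End_{K^\g}(K)$ by the density theorem.
By (Z2) this map is bijective. So $E$ is a semisimple $\mc D$-module, and it contains an invariant of the form $\epsilon-w$ with $w\in K$. Then $c(x)=x(w)$.
\end{proof}

\subsection{Admissible Lie algebras}\label{ss.admissible}
Here and in Sections~\ref{ss.classical}, \ref{s.stabilisers} and \ref{s.main} we assume $p\ge31$.
A {\it big factor} is one of the restricted Lie algebras $\spl_n$, $\so_n$, $\syp_n$ with $n>p$. We call a restricted Lie algebra $\h$
\begin{itemize}
\item {\it small} if $x^{[p]}=0$ for every nilpotent $x\in\h$;
\item {\it basic} if it has a restricted ideal $\m$ such that $\m$ is a restricted quotient of a (possibly empty) product of big factors and $\h/\m$ is small;
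\item {\it admissible} if $\h/\fu$ is basic for some unipotent restricted ideal $\fu$.
\end{itemize}

\begin{lemgl}\label{lem.closure}\
\begin{enumerate}[{\rm(i)}]
\item Products, restricted subalgebras and restricted quotients of small algebras are small.
If a restricted ideal $\fk$ of $\h$ has no non-zero nilpotent elements and $\h/\fk$ is small, then $\h$ is small.
\item Admissibility is inherited by products, by restricted quotients, by extensions with unipotent kernel, and by restricted subalgebras that contain the derived algebra.
\item The Lie algebra of a linear algebraic group is admissible.
\end{enumerate}
\end{lemgl}
\begin{proof}
By the Jordan decomposition, nilpotent elements of a restricted quotient lift to nilpotent elements. Now (i) is clear, and (ii) follows from (i) because big factors are perfect.

For (iii) we may divide by the unipotent radical and assume that the group is connected reductive.
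Let $\m_1,\m_2,\dots$ be the Lie algebras of the simple factors of the simply connected cover of its derived group, and let $\m$ be the sum of the images of those which are big.
This is a restricted ideal. Every nilpotent element lies in the nilradical of a Borel subalgebra, so it is the image of a sum of nilpotent elements $x_i\in\m_i$.
If $\m_i$ is not big, then its Coxeter number is at most $p$, so $x_i^{[p]}=0$. Hence the quotient by $\m$ is small.
\end{proof}

Let $\m$ be a big factor. Let $\fl$ be $\gl_n$ if $\m=\spl_n$, and $\fl=\m$ otherwise.
Let $\fa$ be the quotient of $\fl$ by its centre, and let $\fa'$ be the image of $\m$ in $\fa$.
Then $\fa'$ is simple and $\Der(\fa')=\fa$, and all derivations of $\spl_2$ are inner \cite{Bl}.
Every perfect central extension of $\fa'$ is a quotient of $\m$ \cite{vdK}.
For big factors $\m_i$ we write $\fl_i$, $\fa_i$, $\fa_i'$.

\begin{lemgl}\label{lem.extension}
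Let $\fk$ be a restricted ideal of $\h$ with $\h/\fk$ small. Suppose that one of the following holds.
\begin{enumerate}[{\rm(a)}]
\item $\fk$ has no non-zero nilpotent elements, or $\fk$ is a product of copies of $\spl_2$.
\item $\fk$ is unipotent, or $\fk$ is $\so_n$ or $\syp_n$ with $n>p$.
\item $\fk$ has a unipotent restricted ideal $\fu$ with $\fk/\fu\cong kh$ or $kh\times\syp_n$, $n\ge p$, where $h$ is toral and a lift of $h$ acts on $\fu$ by a non-zero scalar.
\end{enumerate}
Then $\h$ is admissible. In case {\rm(a)} it is small.
\end{lemgl}
\begin{proof}
An ideal with zero centre and only inner derivations is a direct factor. With Lemma~\ref{lem.closure} this gives (a) and (b).
In case (c) denote the lift also by $h$, and let $\gamma$ be the scalar. For $y\in\h$ and $u\in\fu$ we have
$\gamma[y,u]=[[y,h],u]+[h,[y,u]]\in\fu$. So $\fu$ is an ideal of $\h$ and we may assume that $\fu=0$.
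Then $[\fk,\fk]$ is a direct factor of $\h$, and the complementary factor is small by Lemma~\ref{lem.closure}(i).
\end{proof}

\subsection{Modules for the big factors}\label{ss.classical}
Let $\m$ be a big factor, $N=k^n$ its defining module and $L$ the simply connected group with Lie algebra $\m$. Note that $n\ge32$.
The irreducible restricted $\m$-modules are the irreducible $L$-modules with restricted highest weight \cite[II.3.15]{Jan}.
We call $N$ and $N^*$ {\it natural}.
Let $X$ be the space of all $n\times n$ matrices if $\m=\spl_n$, and of the self-adjoint ones otherwise.
Put $\ov X=X/k1$ and let $\ov X_0$ be the image in $\ov X$ of the matrices of trace zero. We call the following modules {\it quadratic}:
\begin{itemize}
\item $\ov X_0$, in all cases;
\item $S^2N$, $\Lambda^2N$ and their duals, if $\m=\spl_n$;
\item the adjoint module, if $\m=\so_n$ or $\syp_n$.
\end{itemize}
The remaining non-trivial irreducible restricted modules are called {\it higher}.
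We extend each irreducible restricted module to a restricted $\fl$-module, in the obvious way if it is trivial, natural or quadratic.
Let $\ell$ be the rank of $L$. We quote two results.
\begin{enumerate}[(M1)]
\item \cite[Thm.~5.1]{Lu} The quadratic modules are irreducible, of dimension at least $\binom n2-2$.
A higher module has dimension greater than $\ell^3/8$ in type $A$ and greater than $\ell^3$ in the other types.
\item \cite[\S12 and Table~1]{GG} Let $b=\frac94(\ell+1)^2,\ 8\ell^2,\ 6\ell^2,\ 2(2\ell-1)^2$ in types $A,B,C,D$ respectively.
If $Y$ is an $L$-module with $Y^\m=0$ and $\dim Y>b$, then $\dim Lx<\rk(x_Y)$ for every non-zero $x\in\m$ with $x^{[p]}=0$.
\end{enumerate}
Here $Lx$ is the adjoint orbit and $x_Y$ is the action of $x$ on $Y$.
In all cases $b\le\frac94n^2$. Since $n\ge32$, a higher module has dimension greater than $b$, and so has the sum of five copies of a quadratic module.
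The matrices of rank $j>0$ form a variety of dimension less than $2nj$. So for $x\ne0$ with $x^{[p]}=0$ we obtain
\begin{equation}\label{eq.rank}
\dim Lx<\begin{cases}
2n\rk(x_Y)&\text{if $Y$ is natural},\\
5\rk(x_Y)&\text{if $Y$ is quadratic},\\
\rk(x_Y)&\text{if $Y$ is higher}.
\end{cases}
\end{equation}

\begin{lemgl}\label{lem.H1}
Let $Y$ be natural or quadratic. Then $\Hr(\m,Y)=0$, unless $p\mid n$ and $Y=\ov X_0$. In that case it is spanned by the class of the extension $\ov X$.
\end{lemgl}
\begin{proof}
The $L$-module $\Hr(\m,Y)$ is a subquotient of $\Hom_k(\m,Y)$ and its weights are divisible by $p$.
The weights of $\Hom_k(\m,Y)$ take values between $-6$ and $6$ on the coroots. So $L$ acts trivially on $\Hr(\m,Y)$.
As $Y^\m=0$, the five-term exact sequence \cite[I.6.6]{Jan} gives $\Hr(\m,Y)=H^1(L,Y)$.
This is the space of homomorphisms to $k$ from the radical of a Weyl module \cite[II.2.14]{Jan}.
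Comparing dimensions, the radical is zero, except that it has dimension one when $p\mid n$ and $Y=\ov X_0$.
The extension $\ov X$ then does not split, since $\ov X^{\,\m}=0$.
\end{proof}

\section{Torsion in the first restricted cohomology group}\label{s.torsion}
In this section $p$ is any prime and $\g$ is any restricted Lie algebra.
Form the Rees algebra $\tilde U=\bigoplus_iU_it^i\subseteq U[t]$.
It is free of finite rank over the polynomial ring $R$ generated by $t$ and the elements $t^p(x^p-x^{[p]})$.
Let $\mc O$ be the localisation of $R$ at the prime ideal $tR$. It is a discrete valuation ring with residue field $K^p$.
Put $A=\mc O\ot_R\tilde U$. The adjoint action makes $A$ a restricted $\g$-module, the action is $\mc O$-linear, and $A/tA=K$.
The next lemma is the counterpart of \cite[Lem.~3]{Ta}. The inequality in it is due to Premet and Skryabin.

\begin{lemgl}\label{lem.torsion}
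We have $M(\g)\ge p^{r(\g)/2}$, and the following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $M(\g)=p^{r(\g)/2}$;
\item the map $A^\g\to K^\g$ is surjective;
\item the $\mc O$-module $\Hr(\g,A)$ is torsion-free.
\end{enumerate}
\end{lemgl}
\begin{proof}
Since $\tilde U[t^{-1}]=U[t,t^{-1}]$, the rank of the free $\mc O$-module $A^\g$ is the rank of $Z$ over $Z_p$. By (Z1) this is $p^{\dim\g}/M(\g)^2$.
By (Z2) the dimension of $K^\g$ over $K^p$ is $p^{\dim\g-r(\g)}$. Everything now follows from the exact sequence
$$0\to A^\g/tA^\g\to K^\g\to\Hr(\g,A)\stackrel{t}{\to}\Hr(\g,A).\qedhere$$
\end{proof}

The first part of the next proof is the analogue for $k[D]/(D^p)$ of the periodicity of symmetric powers found by Almkvist and Fossum \cite{AF} for the cyclic group of order $p$.

\begin{lemgl}\label{lem.splitting}
Let $a\in\g$ with $(\ad a)^p=0$. Then each surjection $U_n\to S^n(\g)$ has a section which commutes with $\ad a$.
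\end{lemgl}
\begin{proof}
Put $D=\ad a$. The derivation $D^p$ vanishes on $U$ and on $S$, so we are dealing with modules over $k[D]/(D^p)$.
For this algebra, free, projective and injective modules are the same.
Let $J_d$ be a Jordan block of size $d\le p$ with generator $y$, and put $Q_n(d)=\big(S(J_d)/(y^p)\big)_n$. We claim that $Q_n(d)$ is free for $n\ge p$.

For $d\ge2$, multiplication by the invariant $D^{d-1}y$ gives exact sequences
$$0\to Q_{n-1}(d)\to Q_n(d)\to Q_n(d-1)\to0.$$
For $1\le n<p$ the module $Q_n(p)=S^n(J_p)$ is a summand of $J_p^{\ot n}$, so it is free.
By descending induction on $d$, the module $Q_n(d)$ is free for $p-d+1\le n<p$. In particular $Q_{p-1}(d)$ is free for $d\ge2$.
Since $Q_n(1)=0$ for $n\ge p$, the claim follows by induction on $d$ and $n$.

Let $J\subseteq\g$ be a Jordan block with generator $y$. We construct $D$-equivariant lifts $\sigma:S^n(J)\to U_n$ of the inclusions $S^n(J)\subseteq S^n(\g)$.
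For $n<p$ we symmetrise. For $n\ge p$ the claim gives $S^n(J)=y^pS^{n-p}(J)\oplus F$ with $F$ free.
We lift $F$ by projectivity and put $\sigma(y^pf)=(y^p-y^{[p]})\sigma(f)$.
Finally, write $\g$ as a direct sum of Jordan blocks and multiply the corresponding lifts in a fixed order.
\end{proof}

\begin{thmgl}\label{thm.criterion}
Suppose that, for generic $\chi$, every nilpotent $a\in\g_\chi$ satisfies $(\ad a)^p=0$. Then $M(\g)=p^{r(\g)/2}$.
\end{thmgl}
\begin{proof}
Let $T$ be the torsion submodule of the finitely generated $\mc O$-module $\Hr(\g,A)$.
By Lemma~\ref{lem.torsion} and Nakayama's Lemma it suffices to show that $T=tT$.
Let $c:\g\to A$ represent an element of $T$, so that $t^jc(x)=[x,u]$ for some $u\in A$, some $j\ge0$ and all $x\in\g$.
After multiplying by a unit of $\mc O$ we may assume that $u\in\tilde U$ and $c(\g)\subseteq\tilde U$.
Let $\ov c:\g\to S$ be the reduction of $c$ modulo $t$.

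Let $\chi$ be as in the hypothesis. For $a\in\g_\chi$, all functions in $a\cdot S$ vanish at $\chi$.
Hence $\ov c(a^{[p]})=a^{p-1}\cdot\ov c(a)$ vanishes at $\chi$.
A semisimple element of $\g_\chi$ is a linear combination of its iterated $p$-th powers, so its image under $\ov c$ vanishes at $\chi$.

Now let $a\in\g_\chi$ be nilpotent. By Lemma~\ref{lem.splitting} there is a $k[t]$-linear isomorphism $\tilde U\cong S[t]$ which commutes with $a$ and is the identity modulo $t$.
Comparing coefficients of $t^j$ in $t^jc(a)=[a,u]$ gives $\ov c(a)\in a\cdot S$. So this function also vanishes at $\chi$.

By the Jordan decomposition in $\g_\chi$, Lemma~\ref{lem.generic} applies to $\ov c$. So $\ov c$ is inner in $K=A/tA$, and the class of $c$ is $t$ times another class.
That class is again torsion. Thus $T=tT$.
\end{proof}

\section{Generic stabilisers}\label{s.stabilisers}
Recall that now $p\ge31$. We write $\h_v$ for the stabiliser in $\h$ of a vector or subspace $v$.
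We shall use the following consequences of Kronecker's classification of pencils.
The endomorphism algebra of a generic pair of maps $k^j\to k^n$ is $k^n$ if $j=n$, and it is $k$ if $j=n\pm1$.

In the first lemma, $\m=\m_1\times\dots\times\m_e$ is a product of big factors and $V_i$ is a non-trivial irreducible restricted $\m_i$-module of dimension $m_i$. We put
$$c_i=2m_i^2\ \text{ if $V_i$ is natural},\qquad c_i=5m_i\ \text{ otherwise}.$$

\begin{lemgl}\label{lem.count}
Let $W=(V_1\ot\dots\ot V_e)^{\oplus d}$ with $d\ge1$, and let $m=\dim W$.
\begin{enumerate}[{\rm(i)}]
\item Suppose that $\sum c_i\le m$, or that $e=1$ and $V_1$ is higher. Let $E$ be a restricted $\m$-module containing $W$.
Then for generic $v\in E$ the stabiliser $\m_v$ has no non-zero nilpotent elements.
\item Suppose that $\sum c_i\le j(m-j)$, or that $e=1$, $d=2$, $V_1$ is natural and $|j-m_1|\le1$.
Then for a generic $j$-dimensional subspace $P\subseteq W$ the stabiliser $\m_P$ has no non-zero nilpotent elements.
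\end{enumerate}
\end{lemgl}
\begin{proof}
Stabilisers are restricted, so we need only consider elements $x=(x_i)\ne0$ with $x^{[p]}=0$. These lie in finitely many orbits of $L=\prod L_i$.
Put $\rho=\rk(x_W)/m$. Nilpotent orbits are cones, so each $x_i$ lies in the closure of $Lx$.
Hence the rank of $x_i$ on $V_i$ is at most $\rho m_i$, and \eqref{eq.rank} gives
\begin{equation}\label{eq.orbit}
\dim Lx<\rho\sum c_i.
\end{equation}

(i). In both cases $\dim Lx<\rk(x_W)$. Each element of $Lx$ kills a subspace of $E$ of codimension at least $\rk(x_W)$. So the union of these subspaces is not dense.

(ii). The second case follows from the facts on pencils, applied to the two projections $P\to V_1$.
For the first case let $P$ be an $x$-stable subspace of dimension $j$. Put
$$\mu_i=\dim\big(\Ker x_W^i/\Ker x_W^{i-1}\big),$$
and define $\lambda_i$ in the same way for $P$. Then $\lambda_i\le\mu_i\le\mu_1=(1-\rho)m$.
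The $x$-stable subspaces with given $(\lambda_i)$ form a variety of dimension
\begin{align*}
\dim\Hom_{k[x]}(P,W)-\dim\End_{k[x]}(P)&=\sum\lambda_i(\mu_i-\lambda_i)\\
&\le\mu_1\sum\Big(\lambda_i-\frac{\lambda_i^2}{\mu_i}\Big)\le\mu_1\Big(j-\frac{j^2}m\Big).
\end{align*}
The sums are over the $i$ with $\mu_i\ne0$, and the last step is the Cauchy--Schwarz inequality.
So the fixed locus of $x$ in the Grassmannian has codimension at least $\rho j(m-j)$. This exceeds $\dim Lx$ by \eqref{eq.orbit}.
\end{proof}

\begin{lemgl}\label{lem.quadratic}
Let $\m$ be a big factor and let $d\ge1$.
\begin{enumerate}[{\rm(i)}]
\item Let $Y$ be a quadratic module, or $S^2N$ or $\Lambda^2N$. The stabiliser in $\fl$ of a generic element of $Y^d$ has one of the types {\rm(a)--(c)} of Lemma~\ref{lem.extension}.
\item Let $p\mid n$. The stabiliser in $\m$ of a generic $d$-tuple of elements of $\ov X$ with prescribed traces has type {\rm(a)}.
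\end{enumerate}
\end{lemgl}
\begin{proof}
If a matrix $C$ is diagonalisable and $[x,C]$ is scalar, then $[x,C]=0$. So we may compute with $X$ in place of $\ov X$.
For $\so_n$ and $\syp_n$ the modules $S^2N$ and $\Lambda^2N$ are $X$ and the adjoint module, in some order.

In the adjoint module of $\so_n$ or $\syp_n$, and in $X$ for $\spl_n$ or $\so_n$, a generic matrix has distinct eigenvalues. In $X$ this remains true if the trace is prescribed.
No non-zero nilpotent matrix commutes with such a matrix.

For $\syp_n$ a generic element of $X$, again with any prescribed trace, is diagonalisable with $n/2$ eigenspaces of dimension two. Its centraliser is $\spl_2^{n/2}$.
Suppose that a nilpotent $(x_i)\in\spl_2^{n/2}$ centralises a second generic element, with blocks $C_{ij}$. The blocks with $i<j$ are generic $2\times2$ matrices, and $x_iC_{ij}=C_{ij}x_j$.
So $x_1$ commutes with $C_{12}C_{23}C_{13}^{-1}$, which has distinct eigenvalues. Hence $x_1=0$, and then all $x_j=0$.
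This proves (ii), and it proves (i) except for $\gl_n$ acting on symmetric or alternating forms.

If the first form is non-degenerate, its stabiliser is $\so_n$ or $\syp_n$. The other forms then become generic elements of $X$, and we are in a case already treated.
There remain alternating forms with $n$ odd. For $d=1$ the radical is a line $N_0$ and the stabiliser is
$\big(\gl(N_0)\times\syp_{n-1}\big)\ltimes\Hom(N/N_0,N_0)$. This has type (c).

For $d=2$ the pencil is a single Kronecker block: $N=N_1\oplus N_2$, with isotropic summands of dimensions $(n\pm1)/2$ paired by a generic pencil.
As a pair of maps $N\to N^*$ it is the sum of two indecomposable pencils. Each has only scalar endomorphisms, and there are homomorphisms between them in one direction only.
So the stabiliser is $kh\ltimes\fu$, where $h$ acts as $1$ on $N_1$ and as $-1$ on $N_2$, and $\fu$ consists of maps from one summand to the other.
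Here $h$ acts on $\fu$ as $\pm2$. Every restricted subalgebra of $kh\ltimes\fu$ is unipotent or has type (c). This covers all $d\ge2$.
\end{proof}

\begin{lemgl}\label{lem.tensor}
Let $\h=\s\times\fl_1\times\dots\times\fl_e$, where $\s$ is small and the $\fl_i$ belong to big factors $\m_i$.
Let $V=V_0\ot V_1\ot\dots\ot V_e$, where $V_0\ne0$ is a restricted $\s$-module and the other $V_i$ are irreducible modules as in Section~\ref{ss.classical}.
Then $\h_v$ is admissible for generic $v\in V$.
\end{lemgl}
\begin{proof}
We use induction on $\dim V$. A factor $\fl_i$ which acts trivially is a direct factor of $\h_v$, so we may assume that there is none.
Put $d=\dim V_0$ and $\m=\prod\m_i$. Then $\h/\m$ is small. So by Lemma~\ref{lem.closure}(i), a stabiliser in $\h$ is small if it contains no non-zero nilpotent element of $\m$.
Since all $m_i\ge32$, a sum of two or more of the $m_i$ is at most $\frac1{16}$ of their product.

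Suppose first that no $V_i$ with $i\ge1$ is natural. The case $e=0$ is trivial.
If $e\ge2$, or if $e=1$ and $V_1$ is higher, then $\h_v$ is small by Lemma~\ref{lem.count}(i).
If $e=1$ and $V_1$ is quadratic, we apply Lemmas~\ref{lem.quadratic}(i) and \ref{lem.extension} to the ideal $(\fl_1)_v$ of $\h_v$.

Now let $V_1$ have the largest dimension $n$ among the natural factors. After twisting by an automorphism we may assume that $V_1=N$.
Write $\h=\fl_1\times\h'$, $\m=\m_1\times\m'$, $V=N\ot W$ and $m=\dim W$. We view $v$ as a map $W^*\to N$.
If $n<m$, then $v$ is surjective and $\h_v$ embeds in $\h'_P$, where $P=(\Ker v)^\perp$ is a generic $n$-dimensional subspace of $W$.
If moreover $\fl_1=\gl_n$, this embedding is an isomorphism.

\smallskip\noindent{\it Case 1: $n\le m/2$.} We show that $\h'_P$ is small. This is clear if $e=1$. Otherwise we check that Lemma~\ref{lem.count}(ii) applies to $\m'$ with $j=n$.
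We have $n(m-n)\ge nm/2$ and $c_i\le2nm_i$ for all $i\ge2$.
If $e\ge3$, then $\sum_{i\ge2}c_i\le nm/8$. If $e=2$ and $V_2$ is not natural, then $c_2\le5m\le nm/2$.
If $e=2$ and $V_2$ is natural, then $m_2\le n\le dm_2/2$.
So either $d=2$ and $n=m_2$, or $d\ge3$ and $n(m-n)\ge m_2(m-m_2)\ge c_2$.

\smallskip\noindent{\it Case 2: $n>m/2$ and $\fl_1=\gl_n$.} If $n\ge m$, then $v$ is injective, and $\h_v$ maps onto $\h'\times\gl(N/v(W^*))$ with unipotent kernel. So it is admissible.
If $n<m$, then $\h_v\cong\h'_P=\h'_{P^\perp}$. This is also the stabiliser of a generic element of $k^{m-n}\ot W^*$ in $\gl_{m-n}\times\h'$.
That module has smaller dimension than $V$, so the induction hypothesis applies. If $m-n\le p$, we count $\gl_{m-n}$ as part of $\s$.

\smallskip\noindent{\it Case 3: $n>m/2$ and $\fl_1=\so_n$ or $\syp_n$.}
Let $q$ be the pull-back to $W^*$ of the form on $N$. It is a generic point of the irreducible variety $\mc Q$ of symmetric, respectively alternating, forms of rank at most $n$.
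The projection of $\h_v$ to $\h'$ lies in $\h'_q$.

Suppose that $e=2$, $d=1$ and $V_2$ is natural. Then $n\ge m$, and $\h'_q$ is admissible by Lemmas~\ref{lem.quadratic}(i) and \ref{lem.extension}.

In all other situations we claim that $\h'_q$ is small. This is clear if $e=1$, so let $e\ge2$.
Let $j$ be the even integer with $m/2-1<j\le m/2+1$. Then $j\le n$ and $j(m-j)\ge m^2/4-1$.
If $e\ge3$, then $\sum_{i\ge2}c_i\le2(m/16)^2$. If $e=2$ and $V_2$ is not natural, then $c_2\le5m$.
If $e=2$, $V_2$ is natural and $d\ge3$, then $c_2\le2m^2/9$. Each of these bounds is at most $m^2/4-1$.
If $e=2$, $V_2$ is natural and $d=2$, then $|j-m_2|\le1$.
So Lemma~\ref{lem.count}(ii) gives a $j$-dimensional $P\subseteq W$ which is stable under no non-zero nilpotent element of $\m'$.
Choose $q_0\in\mc Q$ with radical $P^\perp$. No non-zero nilpotent element of $\m'$ kills $q_0$.
This is an open condition on $\mc Q$, because the projectivised nilpotent cone is complete. The claim follows.

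If $n<m$, then $\h_v$ embeds in the small algebra $\h'_q$.
If $n\ge m$, then $v$ is injective. Let $Y$ be its image and put $Y_0=Y\cap Y^\perp$.
Then $Y_0=0$, unless the form is alternating and $m$ is odd, in which case $Y_0$ is a line.
Let $\mf c$ be the orthogonal or symplectic Lie algebra of $Y^\perp/Y_0$, and consider the map $\h_v\to\h'_q\times\mf c$.
It is surjective. For $Y_0=0$ this follows from $N=Y\oplus Y^\perp$, and for $Y_0\ne0$ from the usual description of the parabolic subalgebra stabilising $Y_0$.
An element of its kernel lies in $\fl_1$ and maps $N$ into $Y^\perp$, $Y^\perp$ into $Y_0$ and $Y_0$ to $0$. So the kernel is unipotent, and $\h_v$ is admissible.
\end{proof}

\begin{thmgl}\label{thm.stabilisers}
Let $\h$ be admissible. Let $E$ be a restricted $\h$-module with an irreducible submodule $V$ such that $E/V$ is trivial of dimension at most one.
Then $\h_v$ is admissible for generic $v\in E$.
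\end{thmgl}
\begin{proof}
Let $\fu$ be a unipotent restricted ideal with $\h/\fu$ basic. It kills $V$, and $\fu E$ is a submodule of $V$.
If $\fu E=V$, then $\fu v=V$ for $v\notin V$. So $\h=\h_v+\fu$, and $\h_v$ is an extension of $\h/\fu$ with unipotent kernel.
We may therefore assume that $\fu E=0$, and then that $\h$ is basic.

Let $\iota:\prod\m_i\to\h$ be a restricted homomorphism, non-zero on each big factor $\m_i$, whose image is an ideal with small quotient.
Each $\iota(\m_i)$ is a perfect ideal of that ideal, so it is an ideal of $\h$. The action on $\iota(\m_i)$ modulo its centre gives a restricted homomorphism $\h\to\fa_i$.
Let $\tilde\h$ be the fibre product of $\h$ and $\prod\fl_i$ over $\prod\fa_i$. It is a central extension of $\h$ by a torus.
The graph of $\iota$ is a restricted ideal $\m\cong\prod\m_i$ of $\tilde\h$.
Indeed, two derivations of a perfect Lie algebra which agree modulo the centre are equal.
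By Lemma~\ref{lem.closure}(i) the quotient $\s=\tilde\h/\m$ is small.
Furthermore, $\tilde\h$ embeds in $\s\times\prod\fl_i$ as a restricted subalgebra containing the derived algebra.
Since $\h_v$ is a quotient of $\tilde\h_v$, we may replace $\h$ by $\tilde\h$.

Let $V'=\bigotimes V_i$ be an irreducible $\m$-submodule of $V$, and let $\h$ act on $V'$ through $\prod\fl_i$.
Then $V_0=\Hom_\m(V',V)$ is a restricted $\s$-module. The evaluation map $V_0\ot V'\to V$ is an injective $\h$-homomorphism, hence an isomorphism.
If $E=V$ or $E\cong V\oplus k$, the theorem now follows from Lemmas~\ref{lem.tensor} and \ref{lem.closure}(ii).

Suppose that $E$ is a non-split extension. Let $\m^\circ$ be the product of the $\m_i$ which kill $V$. It is perfect, so it kills $E$.
It suffices to show that $\h_v/\m^\circ$ is small. This is clear if $\m^\circ=\m$.
Otherwise $V^\m=0$. Then $E$ does not split over $\m$, since $E^\m$ would be an $\h$-stable complement.
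By the K\"unneth formula exactly one factor acts non-trivially, say $\m_1$, and $\Hr(\m_1,V_1)\ne0$.
If $V_1$ is higher, then $(\m_1)_v$ has type (a) by Lemma~\ref{lem.count}(i).
If not, Lemma~\ref{lem.H1} identifies the $\m_1$-module $E$ with the space of tuples in $\ov X^{\,\dim V_0}$ whose vector of traces lies on a given line.
Then $(\m_1)_v$ has type (a) by Lemma~\ref{lem.quadratic}(ii). In both cases Lemma~\ref{lem.extension} shows that $\h_v/\m^\circ$ is small.
\end{proof}

\section{The maximal dimension of a simple module}\label{s.main}
The numbers $M(\g)$ and $r(\g)$ do not depend on the $p$-th power map of $\g$. Neither does the restricted subalgebra $\ad\g$ of $\gl(\g)$.
If $\mf j$ is any ideal of $\g$, then $\g/\mf j$ admits a $p$-th power map by Jacobson's criterion, and $\ad(\g/\mf j)$ is a restricted quotient of $\ad\g$.

\begin{thmgl}\label{thm.main}
Let $p\ge31$ and let $\g$ be a restricted Lie algebra such that $\ad\g$ is admissible. Then $M(\g)=p^{(\dim\g-\ind\g)/2}$.
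In particular, this holds for the Lie algebra of every linear algebraic group over $k$.
\end{thmgl}
\begin{proof}
The second assertion follows from the first by Lemma~\ref{lem.closure}.
By Lemma~\ref{lem.torsion} we only need $M(\g)\le p^{r(\g)/2}$, which we prove by induction on $\dim\g$.
Let $\z$ be the centre of $\g$ and put $\ov\g=\g/\z=\ad\g$.

\smallskip\noindent{\it Step 1.} Suppose that $\dim\z\ge2$. Every simple module is killed by some non-zero subspace $\z'\subseteq\z$, and $r(\g/\z')\le r(\g)$.
So the induction hypothesis gives the result. From now on $\dim\z\le1$.

\smallskip\noindent{\it Step 2.} Suppose that $\g$ has a non-central abelian ideal. Then it has an abelian ideal $I\supset\z$ with $I/\z$ irreducible.
For generic $\lambda\in I^*$ the stabiliser $\q=\g_\lambda$ is a proper restricted subalgebra.
By Theorem~\ref{thm.stabilisers}, applied to $\ov\g$ and $E=I^*$, the algebra $\q/\z$ is admissible.
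So the induction hypothesis applies to $\q'=\q/\Ker\lambda$.

Take a simple module $Y$ with generic $p$-character $\chi$. It has dimension $M(\g)$ by (Z1).
Let $\lambda$ be the weight of a common eigenvector of $I$ in $Y$.
We have $I^{[p]}\subseteq\z$ and $\lambda(y)^p-\lambda(y^{[p]})=\chi(y)^p$ for $y\in I$.
These equations define a finite morphism from $I^*$ onto its Frobenius twist, so $\lambda$ is generic as well.
The eigenspace of $\lambda$ is a $\q'$-module. A simple submodule $Y_0$ of it generates $Y$. Hence
$$M(\g)\le p^{\codim\q}\dim Y_0\le p^{\codim\q+r(\q')/2}.$$
Choose $\xi\in(\q')^*$ such that $B_\xi$ has rank $r(\q')$ and $\xi$ is non-zero on $I/\Ker\lambda$. Lift it to $\q$ and extend it to $\psi\in\g^*$.
Then $I$ is isotropic for $B_\psi$ and $I^\perp=\q$. So $B_\psi$ has rank $2\codim\q+r(\q')$, and $M(\g)\le p^{r(\g)/2}$.

\smallskip\noindent{\it Step 3.} Suppose that all abelian ideals of $\g$ are central, but that $\ov\g$ has a non-zero abelian ideal $\ov J$.
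Its preimage $J$ is not abelian, and the centre of $J$ is $\z$. So $\z=kz$ and $J=V\oplus kz$ is a Heisenberg algebra.
Let $\q=\{x\in\g\,|\,[x,V]\subseteq V\}$. This is a restricted subalgebra, and $\g=\q\oplus V$ because the bracket on $V$ is non-degenerate.
For $y\in J$ we have $(\ad y)^3=0$, so $\ov J$ is a restricted ideal. As $\q/\z\cong\ov\g/\ov J$, the induction hypothesis applies to $\q$.

By (Z1) there is a simple module of dimension $M(\g)$ on which $z$ acts by a scalar $\gamma\ne0$.
The algebra $\mc W=U(J)/(z-\gamma)$ is a Weyl algebra, and its simple modules have dimension $p^{\dim V/2}$.
Since $p\ne2$, the symmetrised quadratic elements give a Lie homomorphism $\mu:\q\to\syp(V)\to\mc W$ with $[\mu(x),v]=[x,v]$ for $v\in V$.
The map $x\mapsto x-\mu(x)$ is then a Lie homomorphism from $\q$ to the centraliser of $\mc W$. By the PBW theorem it gives
$$U(\g)/(z-\gamma)\cong\mc W\ot U(\q)/(z-\gamma).$$
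Thus $M(\g)\le p^{(\dim V+r(\q))/2}$.
Choose $\xi\in\q^*$ with $\xi(z)\ne0$ and $B_\xi$ of rank $r(\q)$, and extend it by zero on $V$. This shows that $r(\g)\ge\dim V+r(\q)$.

\smallskip\noindent{\it Step 4.} Suppose finally that $\ov\g$ has no non-zero abelian ideals.
Then $\ov\g$ is basic, and its ideal $\m$ has zero centre. So $\m=\prod\fa_i'$, and each $\fa'_i$ is an ideal of $\ov\g$.
Let $\mf c_i$ be the derived algebra of the preimage of $\fa_i'$ in $\g$.
It is an ideal of $\g$ and a perfect central extension of $\fa_i'$. So it is $\m_i$ or $\fa'_i$, and $\g$ acts on it through $\g\to\fa_i$.

Let $\chi\in\g^*$ be generic. Its restriction to $\mf c_i$ has the form $y\mapsto\tr(C_iy)$, where $C_i\in\fl_i$ has distinct eigenvalues.
Let $a\in\g_\chi$ be nilpotent, and lift its image in $\fa_i$ to a nilpotent matrix $x_i\in\fl_i$.
Then $[x_i,C_i]$ is scalar, hence zero, and therefore $x_i=0$.
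So the image of $a$ in $\ov\g$ lies in the centraliser of $\m$. This centraliser embeds in the small algebra $\ov\g/\m$.
Hence $(\ad a)^p=0$, and Theorem~\ref{thm.criterion} completes the proof.
\end{proof}

Lemma~\ref{lem.torsion} now gives the following statements about the centre.

\begin{cornn}
Let $p\ge31$ and let $\g$ be the Lie algebra of a linear algebraic group.
Then $Z$ has rank $p^{\ind\g}$ over $Z_p$. For every $f\in S^\g$ there is a non-zero $g\in S$ with $g^pf\in\gr Z$.
\end{cornn}

\begin{remsnn}
1.\ A restricted subalgebra of $\gl_d$ is small when $d\le p$. So Theorem~\ref{thm.main} also contains the main theorem of \cite{MST}.\\
2.\ The bound on $p$ is used in two ways. It makes the exceptional simple Lie algebras small, and it makes the big factors large enough for the estimates in Section~\ref{s.stabilisers}.
For smaller $p$ the same method would require the generic stabilisers of several copies of spin modules, third exterior powers and the minimal modules of the exceptional groups, and of their tensor products.
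We have not determined these.
\end{remsnn}

\end{document}
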